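\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[bottom=3cm,top=3cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\textbf{Self-similar rate of all blow-up solutions near the ground state for the slightly mass-supercritical non-linear Schrödinger equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textsc{Abstract.} We consider the focusing Schrödinger equation with a power slightly above the mass-critical one, in any dimension and without symmetry. We show that a solution whose scale-invariant size is at most slightly larger than that of the ground state either stays bounded in $H^1$ or blows up in finite time at the self-similar rate. We also find the leading order of the constant in this rate. The data are not assumed to be close to a self-similar profile. The proof rests on a conjugate identity for the linearized operators and needs no numerical input.
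\end{quote}

\noindent We consider the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad x\in\R^d,\quad d\ge1,
\end{equation}
for $p$ slightly larger than $p_*=1+\frac4d$. The small parameter is the critical Sobolev index $\sigma=\frac d2-\frac2{p-1}>0$. We write $\|\cdot\|$ for the $L^2$ norm.

For $u_0\in H^1$ there is a maximal solution on $[0,T)$, see \cite{Ca}. It conserves the mass $\|u\|^2$, the momentum $\operatorname{Im}\int\bar u\nabla u$ and the energy $E(u)=\frac12\|\nabla u\|^2-\frac1{p+1}\int|u|^{p+1}$. The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda^2t,\lambda x)$ preserves \eqref{NLS} and the quantity $\|u\|^{1-\sigma}\|\nabla u\|^\sigma$. If $T<\infty$, then $\|\nabla u(t)\|\ge c(T-t)^{-(1-\sigma)/2}$. This is the \emph{self-similar rate}.

Let $\phi$ be the positive radial $H^1$ solution of $\Delta\phi-\phi+\phi^p=0$, and let $Q$ be the one for $p=p_*$, see \cite{Kw}. We shall use the compactness of optimizing sequences for the Gagliardo--Nirenberg inequality, in the following form (see \cite{MR1}).

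\begin{proposition}\label{comp}
If $\|\nabla v_n\|=\|\nabla Q\|$, $\limsup\|v_n\|\le\|Q\|$ and $\frac12\|\nabla v_n\|^2-\frac1{p_*+1}\int|v_n|^{p_*+1}\to0$, then $v_n\to Q$ in $H^1$ up to translations and phases.
\end{proposition}

Self-similar blow-up is expected to be the generic singularity of \eqref{NLS}. For $\sigma$ small, Merle, Raphaël and Szeftel \cite{MRS1} constructed an open set of data leading to it. Bahri, Martel and Raphaël \cite{BMR} constructed exact profiles, and Li \cite{Li} proved their asymptotic stability. These results concern data prepared near a self-similar profile. The stability results also need the Spectral Property of \cite{MR1}, which is proved for $d=1$ and checked numerically for $2\le d\le10$ in \cite{FMR,YRZ}.

For other data, virial arguments give blow-up but no rate \cite{BC,HR,DWZ}. The upper bound of \cite{MRS2} for radial solutions is attained by collapsing rings, which are faster than self-similar. To our knowledge the rate was unknown, in every dimension, even for the data $(1+\epsilon)\phi$ used in \cite{BC} to prove the instability of the ground state. In this paper we determine the rate of \emph{every} blow-up solution up to a size slightly above that of the ground state.

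We first state the spectral tool. Set $V=Q^{4/d}$, $L_+=-\Delta+1-p_*V$ and $L_-=-\Delta+1-V$.

\begin{theorem}\label{T1}
Let $\tau\in\R\setminus\{0\}$ and let $X,Y\in H^1_\loc(\R^d)$ solve
\begin{equation}\label{IntM}
L_-X=\tau Y,\qquad L_+Y=\tau X .
\end{equation}
Assume that $\nabla X,\nabla Y\in L^2$ and, if $d\ge3$, that $X,Y\in L^{2d/(d-2)}$. Then $X=Y=0$.
\end{theorem}

For $d\le10$ this follows from \cite[Theorem 1.1]{Li}, which relies on numerics when $d\ge2$. The case $|\tau|>1$ is due to Kim \cite{Kim}. We give a proof for all $d\ge2$. Our main result is the following.

\begin{theorem}\label{T2}
There is $\alpha>0$, depending only on $d$, with the following property. For every $\theta>0$ there is $\sigma_\theta>0$ such that, if $0<\sigma<\sigma_\theta$ and $u_0\in H^1(\R^d)$ satisfies
\begin{equation}\label{size}
\|u_0\|^{1-\sigma}\|\nabla u_0\|^\sigma\le\|Q\|+\alpha,
\end{equation}
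then one of the following holds.
\begin{itemize}
\item[(i)] $T=+\infty$ and $\|\nabla u(t)\|\le\sigma^{-5}\|\nabla u_0\|$ for all $t\ge0$.
\item[(ii)] $T<+\infty$ and, for $t$ close to $T$,
\[
(1-\theta)\frac{|\log\sigma|}{2\pi}\le(T-t)^{1-\sigma}\,\frac{\|\nabla u(t)\|^2}{\|\nabla Q\|^2}\le(1+\theta)\frac{|\log\sigma|}{2\pi}.
\]
Moreover there are $\lambda(t),\gamma(t),x(t)$, with $x(t)$ convergent as $t\to T$, such that $e^{-i\gamma}\lambda^{2/(p-1)}u(t,\lambda\,\cdot+x(t))$ is within $\theta$ of $Q$ in $\dot H^1$.
\end{itemize}
\end{theorem}

\noindent\textit{Remarks.}
\begin{itemize}
\item Among the data satisfying \eqref{size}, case (ii) is an open condition, since it occurs as soon as the bound in (i) fails at one time. There is no growth in infinite time.
\item Case (ii) holds for $u_0=(1+\epsilon)\phi$ with $0<\epsilon<\alpha/(2\|Q\|)$, which blows up by \cite{BC}. It also holds under \eqref{size} whenever $E(u_0)<0$, because such solutions are unbounded in $H^1$ by \cite{DWZ}. For $d\ge11$, no stable self-similar blow-up was known.
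\item For $\sigma=0$, two blow-up regimes coexist near $Q$, see \cite{MR3,Ra}. The faster one has no counterpart here.
\item The Spectral Property is false for large $d$, as we show at the end of Section 2. The method of \cite{MRS1,Li} therefore cannot reach all dimensions.
\item We do not prove convergence to an exact self-similar profile, and we do not describe the solutions in case (i).
\end{itemize}

The starting point is the method of Rialland \cite{Ri}, which builds on \cite{CGNT,Ma}. There, a conjugate identity $S^2L_+L_-=M_+M_-S^2$ removes the modes due to the symmetries, and positivity properties of $M_\pm$ exclude internal modes and resonances. A first virial estimate then only has to hold up to a localized error. For radial functions in dimension $d$ we replace $S^2$ by a product of two different factors. A related factorization, with another second factor, appears in \cite{Kim}. As in \cite{CM}, we control the localized error by a linear estimate and not by a second virial.

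The profiles $Q_b$, the local virial identity and the use of the mass flux come from Merle and Raphaël \cite{MR1,MR2,MR3}. The balance between this flux and $\sigma$ comes from \cite{MRS1}. Section 1 contains preliminaries, Section 2 proves Theorem \ref{T1}, and Section 3 proves Theorem \ref{T2}.

We write $\la g,h\ra=\operatorname{Re}\int g\bar h$, $\Lambda=\frac d2+y\cdot\nabla$, $r=|y|$ and $\eps=\eps_1+i\eps_2$. The constants $c$, $C$ and those in $\lesssim$ depend only on $d$. We set
\[
\|\eps\|_\loc=\|\la y\ra^{-2}\eps\|,\qquad\E=\|\nabla\eps\|^2+\|\eps\|_\loc^2,
\]
and recall the Hardy inequality $\int|\eps|^2\la y\ra^{-3}\lesssim\|\nabla\eps\|^2+\int_{r\le1}|\eps|^2$. We fix a smooth radial cut-off $\chi$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, with $\chi'<0$ in between, and we put $\chi_A=\chi(\cdot/A)$. For small $b\neq0$,
\[
\eta_b=\frac1{|\log|b||},\qquad A_b=e^{\sqrt{\eta_b}/|b|},\qquad\Gamma_b=e^{-\pi/|b|},\qquad\Upsilon_b=\Gamma_bA_b^{1/20},\qquad\Upsilon^+_b=\Gamma_bA_b^{1/10}.
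\]
The last three vanish at $b=0$ by convention. As $b\to0$, the quantities $|b|^{-C}$ and $e^{C\eta_b/|b|}$ are smaller than any positive power of $A_b$, and $A_b^C$ is smaller than any negative power of $\Gamma_b$.

\section{Preliminaries}

\subsection{The ground state}

We have $\ker L_-=\operatorname{span}Q$, $\ker L_+=\operatorname{span}\nabla Q$, and
\[
L_+\Lambda Q=-2Q,\qquad L_-(yQ)=-2\nabla Q,\qquad L_-(r^2Q)=-4\Lambda Q .
\]
Let $\rho$ be the radial decaying solution of $L_+\rho=r^2Q$, and let $d_0=\frac12\la Q,\rho\ra=\frac14\|yQ\|^2$. Let $\mathcal C\eps$ be the vector of the scalar products of $\eps_1$ with $Q,yQ,r^2Q$ and of $\eps_2$ with $\Lambda Q,\nabla Q,\rho$. By \cite{We,Kw},
\begin{equation}\label{coer}
\la L_+\eps_1,\eps_1\ra+\la L_-\eps_2,\eps_2\ra\ge c\|\eps\|_{H^1}^2-C|\mathcal C\eps|^2 .
\end{equation}

In the rest of Section 1.1 and in Section 1.2, $d\ge2$. Put $\nu=\frac d2$, $a=\frac4d$ and
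\[
m=-\frac{Q'}Q,\qquad q=\frac rm,\qquad\bar q=q+\nu,\qquad k=\frac{q'}r,\qquad\tilde k=\frac1\nu-k,\qquad J=Vq^2 .
\]
The functions $q,k,J$ are smooth and even in $r$. The usual asymptotics of $Q$ give $m=1+\frac{d-1}{2r}+O(r^{-2})$ and $m^{(n)}=O(r^{-2})$ for $n\ge1$. Hence $k\sim1/r$ and $\bar q^2-r^2\to+\infty$. Since $m'=1/q-m^2k$, the equation of $Q$ gives the first relation below, and the other two follow by differentiation:
\begin{equation}\label{ode}
J+r^2(1+k)=q^2+dq,\qquad J'=-\frac{2r\tilde kJ}q,\qquad rk'=2kq+(d-2)k-2+\frac{2\tilde kJ}q .
\end{equation}
With $q_0=q(0)$ we get $J(0)=q_0^2+dq_0$ and $k(0)=\frac{q_0+\nu}{\nu(\nu+1)}$. Set $r_0^2=dq_0$ and $w=r_0^2(r_0^2+r^2)^{-2}$.

\begin{lemma}\label{L1}
We have $q_0<1$, $\ 1/\bar q\le k<1/\nu$ and $k'\le0$. Moreover
\[
(\nu+1)e^{-2q/\nu}\le J\le J(0)<d+1,\qquad V\le d(d+1)w,\qquad\frac{q'}q\le\frac{2r}{r_0^2+r^2}.
\]
\end{lemma}

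\begin{proof}
Let $h=2q+d-2-2J/q$, so that $h(0)=-d-2$. We have $(Vq)'=-rV(a-k)$, and \eqref{ode} gives
\[
rk'=hk+2\Big(\frac{Vq}\nu-1\Big),\qquad r\tilde k'=h\tilde k+a(1-q),\qquad rk''=(h-1)k'+2r\big(k^2-\tilde k(a-k)V\big).
\]
We read these as linear equations with a source, and use integrating factors.

\emph{Proof of $k>0$.} We have $k(0)>0$. At a first zero of $k$, we would have $Vq\le\nu$. As $Vq$ decreases while $k<a$, the source would then stay negative, and so would $k$. This contradicts $k\sim1/r$. Thus $q$ is increasing.

\emph{Proof of $\tilde k>0$.} If $\tilde k\le0$ at a point where $q\ge1$, then $\tilde k\le0$ from there on, which contradicts $k\to0$. Since $\tilde k(0)=\frac{1-q_0}{\nu(\nu+1)}$, this forces $q_0<1$. Where $q\le1$ the source is nonnegative, so $\tilde k>0$ there too.

\emph{Proof of $k'\le0$.} Suppose $k'>0$ on a maximal interval $(r_1,r_2)$; then $r_2<\infty$. On this interval $k^2-\tilde k(a-k)V$ increases, and it is nonpositive at $r_2$. So it is negative on $(r_1,r_2)$. Together with $k'(r_1)=0$, this gives $k'<0$ there, a contradiction.

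\emph{Proof of $Z:=k\bar q-1\ge0$.} Let $\varrho=r^2/\bar q^2$, which is less than $1$ by \eqref{ode}, and let $\Sigma=\varrho+2J/\nu-2$. Then
\[
rZ'=\big(h+\varrho(2+Z)\big)Z+\Sigma,\qquad\Sigma'=\frac{2r}{\bar q^2}\Big[1-\varrho(1+Z)-\frac{2J}\nu\Big(\frac{\bar q}\nu-\frac{\bar q}qZ\Big)\Big].
\]
Where $\Sigma=0$ and $Z\le0$, the bracket equals $1-\varrho-(2-\varrho)\frac{\bar q}\nu+Z\big((2-\varrho)\frac{\bar q}q-\varrho\big)<0$. Suppose $Z<0$ on a maximal interval $(r_1,r_2)$. The equation of $Z$ gives $\Sigma(r_1)\le0$. Hence $\Sigma<0$ on $(r_1,r_2]$, and $Z$ cannot return to $0$. So $r_2=\infty$ and $(\bar q^2-r^2)'=2rZ<0$ for large $r$, which is false.

\emph{Consequences.} The inequality $Z(0)\ge0$ means $J(0)\ge\nu$. Also $\frac{d\log J}{dq}=-\frac{2\tilde k}{kq}\in[-\frac2\nu,0]$, and
\[
J(0)e^{2q_0/\nu}\ge\nu+2q_0+2q_0^2/\nu\ge\nu+J(0)/\nu\ge\nu+1 .
\]
This gives the bounds on $J$. Next, $q_0+\frac12r^2k\le q\le q_0+r^2/d$. The upper bound gives $V'/V=-ar/q\le-4r/(r_0^2+r^2)$, so $V\le V(0)r_0^2w=d(d+q_0)w$. The lower bound and $k<1/\nu$ give the estimate of $q'/q=rk/q$.
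\end{proof}

\subsection{Conjugate identity}

On radial functions, with adjoints taken in $L^2(r^{d-1}dr)$, let $S=\partial_r+m$ and $\tilde S=\partial_r+m-\frac1r$. Then $L_-=S^*S$, and the kernel of $\tilde SS$ is spanned by $Q$ and $r^2Q$. Define
\[
M_+=L_-+\frac{2d}{r^2}+2m'-\frac{2m}r,\qquad M_-=L_++\frac{2d}{r^2}+6m'+\frac{2m}r .
\]

\begin{lemma}\label{L2}
We have $M_+=\tilde S\tilde S^*$ and $\tilde SSL_+L_-=M_+M_-\tilde SS$.
\end{lemma}

\begin{proof}
Conjugate by $r^{(d-1)/2}$. Then $S=\partial_r-n$ and $\tilde S=\partial_r-\tilde n$, where $n=\frac{d-1}{2r}-m$ and $\tilde n=n+\frac1r$. The potentials of $L_-$ and $\tilde S\tilde S^*$ are $n^2+n'$ and $\tilde n^2-\tilde n'$, which gives the first identity.

It remains to show $SL_+S^*=\tilde S^*M_-\tilde S$. Both sides have the form $\partial_r^4-\partial_rA_1\partial_r+A_0$. On the left, $A_1=2(n^2-n')-aV$. On the right, $A_1=U+\tilde n^2+3\tilde n'$, where $U=n^2+n'-aV+2d/r^2+6m'+2m/r$ is the potential of $M_-$. These two expressions agree. In the original variables, both sides annihilate $rQ$, because $\tilde S(rQ)=0$ and $L_+S^*(rQ)=-2L_+\Lambda Q=4Q$. So the coefficients $A_0$ agree as well.
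\end{proof}

\subsection{Almost self-similar profiles}

Let $d\ge1$. Take a smooth nonincreasing $\chi_0$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put
\[
U_b=\frac{b^2r^2}4\,\chi_0\Big(\frac{|b|r-2}{\eta_b}\Big),\qquad\Theta_b(r)=\int_0^r\Big(1-\frac{b^2z^2}4\Big)_+^{1/2}dz .
\]
Thus $1-U_b\ge\eta_b/2$ and $\Theta_b(\infty)=\frac\pi{2|b|}$.

\begin{lemma}\label{L3}
For $|b|$ and $\sigma$ small, the equation $\Delta P-(1-U_b)P+P^p=0$ has a positive radial solution $P_b$, of class $C^1$ in $b$, with $P_0=\phi$ and
\[
|\nabla P_b|+|\nabla^2P_b|\lesssim P_b\lesssim e^{-r/2},\qquad|\partial_bP_b|+|\nabla\partial_bP_b|\lesssim|b|e^{-r/3},\qquad P_b\le A_b^{1/100}e^{-\Theta_b}.
\]
As $(b,\sigma)\to0$, we have $P_b\to Q$ in $C^1_\loc$ and $\|P_b\|^2-\|\phi\|^2=(d_0+o(1))b^2$. The function $Q_b=P_be^{-ibr^2/4}$ satisfies
\begin{equation}\label{Qb}
\Delta Q_b-Q_b+f(Q_b)+ib\Lambda Q_b=\Psi_b:=\Big(\frac{b^2r^2}4-U_b\Big)Q_b,\qquad\|\la y\ra^4\Psi_b\|_{H^1}^2+|\la\Psi_b,\Lambda Q_b\ra|\le\Upsilon_b .
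\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\eta_b$. Since $L_+$ is invertible on radial functions, $\phi\to Q$ as $\sigma\to0$, with uniform exponential decay.

The operator $-\Delta+1-U_b-p\phi^{p-1}$ is uniformly invertible from the space of radial functions normed by $(\int|\nabla g|^2+(1-U_b)g^2)^{1/2}$ to its dual. Otherwise, a normalized sequence of approximate zeros, with $(b,\sigma)\to0$, would converge locally to a radial element of $\ker L_+$, that is, to $0$. The term $\int\phi^{p-1}g^2$ would then vanish in the limit, contradicting the normalization.

The inverse thus has norm $\lesssim1/\eta$ from $H^{-1}$ to $H^1$. As $\|U_b\phi\|\lesssim b^2$ and $f'$ is Hölder continuous, the contraction principle gives $P_b$ with $\|P_b-\phi\|_{H^1}\le|b|^{3/2}$. It is $C^1$ in $b\ne0$ by the implicit function theorem, and $\|P_b-\phi\|_\infty\le|b|^c$ by elliptic regularity. In particular $|P_b|^{p-1}\le(1-U_b)/8$ outside a fixed ball, and $|P_b|^{p-1}\le\eta^2/4$ for $r\ge C|\log\eta|$. The maximum principle gives $P_b>0$, and the Harnack inequality gives the bounds on $\nabla P_b$ and $\nabla^2P_b$.

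Let $\tilde\Theta=\int_0^r(1-U_b)^{1/2}$. Then $\tilde\Theta\ge\frac\pi4r$ and $\tilde\Theta\ge\Theta_b+(r-2/|b|)_+$. Apply Agmon's identity
\[
\int|\nabla(e^\varphi P_b)|^2+\big(1-U_b-|\nabla\varphi|^2-P_b^{p-1}\big)e^{2\varphi}P_b^2=0
\]
to truncations of $\varphi=\frac34\tilde\Theta$ and of $\varphi=(1-\eta)\tilde\Theta$. With local elliptic estimates, this gives $P_b\lesssim e^{-r/2}$ and $P_b\lesssim\eta^{-C}e^{-(1-\eta)\tilde\Theta}$. The second bound also proves the estimates in \eqref{Qb}, since $\Theta_b\ge(\frac\pi2-C\eta)/|b|$ on the support of $\Psi_b$.

Finally, $(-\Delta+1-U_b-pP_b^{p-1})\partial_bP_b=(\partial_bU_b)P_b$ with $|\partial_bU_b|\lesssim|b|\la r\ra^3$. Uniform invertibility and the weight $\varphi=\frac12\tilde\Theta$ give the bound on $\partial_bP_b$. Passing to the limit in this equation gives $b^{-1}\partial_bP_b\to\rho/2$, and hence the expansion of the mass.
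\end{proof}

\section{Non-existence of internal modes}

The next lemma is the positivity property of the transformed operators.

\begin{lemma}\label{L4}
Let $d\ge2$. There are functions $\psi_\pm$, each equal to $r^2$ times a smooth positive even function, such that $\psi_\pm'/\psi_\pm=O(1/r)$ and such that $W_\pm=M_\pm\psi_\pm/\psi_\pm$ satisfy $W_\pm>0$ and $W_+W_->1$.
\end{lemma}

\begin{proof}
Let $F_0=m^2(1+k)=1+d/q-V$ and $G_0=m^2(1-k)=\tilde Sm$. From \eqref{ode} we find
\begin{gather*}
\tilde S^*F_0=m(1-p_*V),\qquad\tilde S(mV)=V(G_0-am^2),\qquad M_-=M_++\tfrac8q-4m^2k-aV,\\
M_-(m^2)=m^2\Big[1+(a-1)V+(1+k)\big(\tfrac4q-2m^2k\big)\Big].
\end{gather*}
Since $G_0=2m^2-F_0$, it follows that
\begin{equation}\label{FG}
M_+F_0-G_0=p_*Vm^2(a-1+k),\qquad M_-G_0-F_0=Vm^2\big(a(3-a)-1-k\big).
\end{equation}
We show that $W_->\frac{1+k}{1-k}$ for all $d$, and that $W_+>\frac{1-k}{1+k}$ for $d\ne5$. The case $d=5$ is treated last.

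\emph{The operator $M_-$.} If $d\le8$, take $\psi_-=G_0$. Indeed, $k<a/2$ gives $a(3-a)-1-k>(a-\frac12)(2-a)\ge0$.

If $d\ge9$, take $\psi_-=gG_0$ with $g=(r_0^2+r^2)^{3-\nu}$. By Lemma \ref{L1}, $rG_0'/G_0\ge2-4r^2/(r_0^2+r^2)$. Therefore
\[
-\frac{\Delta g}g-2\frac{g'G_0'}{gG_0}\ge(d-6)(d+4)w .
\]
On the other hand, \eqref{FG} and $k<a/2$ give $(M_-G_0-F_0)/G_0\ge-(1-2a)V\ge-(d-8)(d+1)w$. The sum of these two lower bounds is $(5d-16)w>0$.

\emph{The operator $M_+$.} If $d\le4$, then $a\ge1$ and $\psi_+=F_0$ works. If $d\ge6$, take $\psi_+=gF_0$ with $g=q^{-j}$ and $j=\nu-2$. By \eqref{ode},
\[
rF_0'=m^2\Big(\frac{aJ}q-dk\Big),\qquad-q^2\frac{\Delta g}g=j\big(2r^2k-2q(1+k)+aJ\big)-j(j-1)r^2k^2 .
\]
Eliminating $r^2$ by \eqref{ode}, we get $q^2(M_+\psi_+-gG_0)/(gm^2)=J\mathcal A+jqk\mathcal B$, where
\begin{align*}
\mathcal A&=\big(1-\tfrac2\nu\big)^2(1-\nu k)^2+k\big(3-\tfrac2\nu-(\nu-2)k\big)\ge2k,\\
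\mathcal B&=2\bar q+2\nu-4-\tfrac2k-k\big((\nu-3)\bar q+\nu^2+\nu+2\big).
\end{align*}
The difference between $\mathcal B$ and its value at $k=1/\bar q$ is
\[
(k-1/\bar q)\big(2\bar q/k-(\nu-3)\bar q-\nu^2-\nu-2\big).
\]
This is nonnegative, because $1/k\ge\nu$ and $\bar q\ge\nu$. Hence $\bar q\mathcal B\ge(\nu-1)q-2\nu-2$.

Put $z=q/\nu$. The function $(1+z)e^{-2z}$ is convex on $[0,\infty)$. Its tangent at $z=1$ and the inequality $e^{-2}>\frac2{15}$ show that it is at least $\frac2{15}(5-3z)$. By Lemma \ref{L1}, $J\bar q\ge\frac2{15}\nu(\nu+1)(5-3z)$, so that
\[
\frac{\bar q}{\nu k}(J\mathcal A+jqk\mathcal B)\ge\nu(\nu-1)(\nu-2)z^2-2(\nu+1)\big(\nu-\tfrac85\big)z+\tfrac43(\nu+1).
\]
The right side is positive if $3(\nu+1)(\nu-\frac85)^2<4\nu(\nu-1)(\nu-2)$. With $\nu=3+n$, this reads
\[
3n^3+20.4n^2+39.48n+23.52<4n^3+24n^2+44n+24,
\]
which holds for $n\ge0$.

\emph{The case $d=5$.} Take $\psi_+=F_0$ and $\psi_-=G_0$. By \eqref{FG},
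\[
W_+W_-=\Big(1+\frac{9(k-\frac15)}{5(1-k)}V\Big)\Big(1+\frac{\frac{19}{25}-k}{1+k}V\Big).
\]
This exceeds $1$ if $k\ge\frac15$. Otherwise $q>\frac52$ and $V=J/q^2<1$. The right side is then a concave function of $V$. It equals $1$ at $V=0$ and is at least $\frac{16}{25}\cdot\frac{44}{25}>1$ at $V=1$. So $W_+W_->1$, and $W_+>0$ because $W_->0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $\tau>0$ and that $X,Y$ are real. For $d\ge2$ we may also assume that they are radial functions times one spherical harmonic of degree $\ell$; for $d=1$, read $\ell=0$ in the asymptotics below. The functions $Y\pm X$ solve $-\Delta g+(1\mp\tau)g=O(V(|X|+|Y|))$. Standard asymptotics for ordinary differential equations leave the following behaviours at infinity, which may be differentiated.
\begin{itemize}
\item If $\tau<1$, then $X$ and $Y$ decay exponentially.
\item If $\tau=1$, then $X$ and $Y$ equal $Cr^{2-d-\ell}$ (a constant if $d=1$) up to exponentially small terms.
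\item If $\tau>1$, then $(X,Y)\sim Cr^{-(d-1)/2}e^{-\sqrt{1+\tau}\,r}(1,-1)$, with $C\ne0$ unless $X=Y=0$.
\end{itemize}
For $d=1$, \cite[Theorem 1.1]{Li} states that \eqref{IntM} has no nonzero $L^2$ solution, and no nonzero bounded solution if $\tau=1$. No numerics are involved in this dimension, and the theorem follows. Let now $d\ge2$.

If $\ell=0$, put $G=\tilde SSX$ and $F=\tau^{-1}M_-G$. These are $r^2$ times smooth even functions, and Lemma \ref{L2} gives
\[
M_-G=\tau F,\qquad M_+F=\tau G .
\]
It suffices to prove $G=0$. Indeed, then $X\in\operatorname{span}(Q,r^2Q)$, so $\tau^2X=L_+L_-X\in\operatorname{span}Q$, and thus $X=Y=0$.

\emph{Case $\tau>1$.} This sign argument comes from \cite{CGP,Kim}. If $\ell\ge1$, both $L_\pm$ are nonnegative on the sector, since $-Q'>0$ is a zero mode of $L_+$ for $\ell=1$. A nonzero solution has $XY<0$ for large $r$. Let $r_1$ be the last zero of $XY$, or $r_1=0$ if there is none, and say $X$ is the factor that vanishes. Then $\int_{r>r_1}XL_-X=\tau\int_{r>r_1}XY<0$, a contradiction. If $\ell=0$, then $G\sim(\sqrt{1+\tau}-1)^2X$ and $F\sim-G$. The same argument applies to $M_\pm$, which are nonnegative by Lemma \ref{L4}.

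\emph{Case $\tau\le1$, $\ell=0$.} Integration by parts gives
\[
\int\psi_+^2\big((F/\psi_+)'\big)^2+\psi_-^2\big((G/\psi_-)'\big)^2+W_+F^2+W_-G^2-2\tau FG=0 .
\]
We check the boundary terms at infinity when $\tau=1$. If $d\ge3$, they vanish because $F,G=O(r^{2-d})$ and $F',G'=O(r^{1-d})$. If $d=2$, then $(F,G)$ is a multiple of $(F_0,G_0)=(\psi_+,\psi_-)$ up to exponentially small terms, by \eqref{FG} and $\tilde SS1=G_0$. Since $W_+W_->1\ge\tau^2$, we obtain $G=0$.

\emph{Case $\tau\le1$, $\ell\ge1$.} By stereographic projection, the eigenvalues of $-\Delta g=\mu wg$ are $(d-2+2n)(d+2n)$, $n\ge0$. The eigenfunctions come from the spherical harmonics of degree $n$ on $\mathbb S^d$. Our sector only meets the degrees $n\ge\ell$, and it meets the degree $\ell$ in one dimension. Lemma \ref{L1} gives $V<d(d+2)w$ and $p_*V<(d+2)(d+4)w$. Hence the quadratic form
\[
\int|\nabla Y|^2-p_*VY^2+|\nabla X|^2-VX^2+(X^2+Y^2-2\tau XY)
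\]
is positive definite on the sector if $\ell\ge2$. If $\ell=1$, it is positive definite on a subspace of codimension one. A solution of \eqref{IntM} lies in the kernel of this form, which settles $\ell\ge2$. If $\ell=1$, the form is negative at $(X,Y)=(\epsilon rQ,-Q')$ for small $\epsilon>0$. A nonzero solution would then give a plane on which the form is nonpositive, which is impossible.
\end{proof}

Let $\mathcal L(Z_1,Z_2)=(L_-Z_2,-L_+Z_1)$. We shall use Theorem \ref{T1} through the following estimate.

\begin{corollary}\label{C1}
For every $\kappa>0$ there are $R$ and $C_\kappa$ such that, for all $\tau\in\R$ and $Z\in H^1(\R^d;\mathbb C^2)$,
\[
\|Z\|_\loc^2\le\kappa\|\nabla Z\|^2+C_\kappa\|(\mathcal L-i\tau)Z\|_{H^{-1}(B_R)}^2+C_\kappa|\mathcal CZ|^2 .
\]
\end{corollary}

\begin{proof}
Otherwise there are $Z_n$ and $\tau_n$ with $\|Z_n\|_\loc=1$, $\|\nabla Z_n\|^2\le1/\kappa$, $\mathcal CZ_n\to0$, and $(\mathcal L-i\tau_n)Z_n\to0$ in $H^{-1}_\loc$. By the Hardy inequality, a subsequence converges for $\|\cdot\|_\loc$ to some $Z\ne0$. This limit has the integrability required in Theorem \ref{T1}, and $\mathcal CZ=0$.

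If $|\tau_n|\to\infty$, then $Z_n\to0$ in $H^{-1}_\loc$, which is absurd. So $\mathcal LZ=i\tau Z$ for some real $\tau$. If $\tau\ne0$, Theorem \ref{T1} applied to $(X,Y)=(-iZ_2,Z_1)$ gives $Z=0$. If $\tau=0$, then $Z\in\ker L_+\times\ker L_-$, and $\mathcal CZ=0$ again gives $Z=0$.
\end{proof}

\noindent\textit{Remark.} The Spectral Property of \cite{MR1} requires in particular that $-\Delta-\frac2d\,r^2V/q$ be positive on the radial functions satisfying two linear conditions. Let $d\to\infty$ and $z=1+r^2/r_0^2\in[\frac52,\frac72]$. By Lemma \ref{L1} and its proof, $\frac13<q_0<1$, $q\sim q_0z$ and $J\sim dq_0$. Therefore
\[
\frac2d\,\frac{r^4V}q\sim2d^2\frac{(z-1)^2}{z^3}\ge0.28\,d^2,
\]
whereas the Hardy constant is less than $d^2/4$. Testing with $r^{1-\nu}g(\log r)$, with $g$ supported in the corresponding interval, gives at least $cd$ negative directions. So the Spectral Property fails for all large $d$.

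\section{Self-similar blow-up}

\subsection{Modulation decomposition}

Let $\delta>0$ be a small constant depending only on $d$. In Sections 3.1 to 3.3, $o(1)$ denotes a quantity that tends to $0$ with $\delta+\sigma$. Let $u$ be a solution whose energy and momentum are bounded by $C$. We write
\[
u(t,x)=\lambda^{-\frac2{p-1}}e^{i\gamma}v(s,y),\qquad y=\frac{x-x(t)}\lambda,\qquad\frac{ds}{dt}=\frac1{\lambda^2},\qquad v=Q_b+\eps,
\]
and impose
\begin{equation}\label{orth}
\la\eps,r^2Q_b\ra=\la\eps,yQ_b\ra=\la\eps,i\Lambda Q_b\ra=\la\eps,i\rho\ra=0 .
\end{equation}
At $b=\sigma=0$, the variations of $(\lambda,x,b,\gamma)$ are $\Lambda Q$, $\nabla Q$, $-\frac i4r^2Q$ and $iQ$. Their matrix against the four test functions is triangular and invertible. The implicit function theorem thus gives $C^1$ parameters as long as $|b|+\|\eps\|_\loc$ is small.

The mass of $v$ is $\lambda^{-2\sigma}\|u_0\|^2$, so $\|\eps\|$ does not stay small. We use instead the scale-invariant norm
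\[
\|\eps\|_B=\sup_{R>0}R^{-\sigma}\|\Pi_R\eps\|\le\|\eps\|_{H^1},
\]
where $\Pi_R$ is the Fourier projector on $\{1\le R|\xi|<2\}$. We work on an interval $I=[s_0,s^*)$ on which
\begin{equation}\label{boot}
|b|+\E^{1/2}+\|\eps\|_B<\delta,\qquad\lambda<\sigma^3 .
\end{equation}
The energy and the momentum of $v$ are those of $u$ multiplied by $\lambda^{2-2\sigma}$ and $\lambda^{1-2\sigma}$. Both are therefore $O(\sigma^2)$ on $I$.

We have $\|\Pi_R\eps\|\le\min(R^\sigma\|\eps\|_B,R\|\nabla\eps\|)$. Bernstein's inequality gives $\|\Pi_R\eps\|_{p+1}\lesssim R^{-\vartheta}\|\Pi_R\eps\|$, where $\vartheta=\frac{d(p-1)}{2(p+1)}$ is close to $\frac d{d+2}$. Summing over dyadic $R$, we get
\begin{equation}\label{GN}
\int|\eps|^{p+1}\lesssim\delta^{p-1}\|\nabla\eps\|^2,\qquad\Big|\operatorname{Im}\int\bar\eps\nabla\eps\Big|\lesssim\delta(\|\nabla\eps\|+\sigma).
\end{equation}
For the first bound we split the sum at $R^{1-\sigma}=\|\eps\|_B/\|\nabla\eps\|$. For the second we split it at $R=\delta/(\|\nabla\eps\|+\sigma)$, where $R^{2\sigma}\le2$.

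Let $\mu_1=\lambda_s/\lambda+b$, $\mu_2=x_s/\lambda$, $\mu_3=\gamma_s-1$, $\mu_0=\sigma(b-\mu_1)$ and $\mathcal M=\mu_1\Lambda+\mu_2\cdot\nabla-i\mu_3+\mu_0$. Then
\begin{gather}
v_s=i\big(\Delta v-v+f(v)+ib\Lambda v\big)+\mathcal Mv,\label{eqv}\\
\eps_s=i\mathbf L\eps+iN+i\Psi_b-b_s\partial_bQ_b+\mathcal Mv.\label{eqe}
\end{gather}
Here $\mathbf L=\Delta-1+f'(Q_b)+ib\Lambda$ is symmetric for $\la\cdot,\cdot\ra$, and $N=f(v)-f(Q_b)-f'(Q_b)\eps$.

\begin{lemma}\label{L5}
Let $\mathcal V=\int V(p_*\eps_1^2+\eps_2^2)$ and $e_*=\frac{p_*-1}{p_*+1}\int Q^{p_*+1}$. On $I$ we have
\begin{gather}
2\la\eps,Q_b\ra=\sigma e_*+\|\nabla\eps\|^2-\mathcal V+o(1)(\E+\sigma)+O(\Upsilon_b),\label{en}\\
|\mathcal C\eps|+|b_s|+\textstyle\sum_j|\mu_j|\le o(1)\E^{1/2}+C(\sigma+\Upsilon_b^{1/2}),\label{mod}\\
|b_s|+|\mu_1|\lesssim\E+\sigma+\Upsilon_b,\qquad b_s\ge c(\E+\sigma)-C\|\eps\|_\loc^2-C\Upsilon_b.\label{vir}
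\end{gather}
\end{lemma}

\begin{proof}
Pairing \eqref{Qb} with $\Lambda Q_b$ gives $2E(Q_b)=\sigma\frac{p-1}{p+1}\int|Q_b|^{p+1}+O(\Upsilon_b)$. By \eqref{Qb} and \eqref{orth}, the linear term in the expansion of $E(Q_b+\eps)$ is $-\la\eps,Q_b+\Psi_b\ra$. Here $|\la\eps,\Psi_b\ra|\le\Upsilon_b+o(1)\E$, because $\Psi_b$ is supported in $r\ge1/|b|$. The remaining terms equal $\frac12(\|\nabla\eps\|^2-\mathcal V)+o(1)\E$, by \eqref{GN} and the Hölder continuity of $f'$. This proves \eqref{en}.

The momentum and \eqref{GN} give $\la\eps_2,\nabla Q\ra=o(1)(\E^{1/2}+\sigma)$. With \eqref{orth} and \eqref{en}, this bounds $\mathcal C\eps$. Now differentiate \eqref{orth} and use \eqref{eqe}. The matrix acting on $(\mu_1,\mu_2,b_s,\mu_3)$ is uniformly invertible. The terms $i\mathbf L\eps+iN$ contribute $O(|\mathcal C\eps|)+o(1)\E^{1/2}$, by the relations of Section 1.1. This proves \eqref{mod}.

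For \eqref{vir} we use two exact consequences of \eqref{Qb}:
\begin{align*}
\mathbf L\Lambda Q_b&=2Q_b-2ib\Lambda Q_b+(\Lambda+2)\Psi_b+\sigma(p-1)f(Q_b),\\
\mathbf L(ir^2Q_b)&=4i\Lambda Q_b-2br^2Q_b+ir^2\Psi_b .
\end{align*}
We have $|N|\lesssim|Q_b|^{p-2}|\eps|^2$ if $p\le2$, with an extra term $|\eps|^p$ if $p>2$. Also $|\Lambda Q_b|\lesssim\la y\ra^2|Q_b|$. So the pairings of $N$ with $\Lambda Q_b$ and $ir^2Q_b$ are $O(\|\eps\|_\loc^2)+o(1)\E$. Moreover $\Lambda Q_b$, $\nabla Q_b$ and $iQ_b$ are orthogonal to $i\Lambda Q_b$, while $\la Q_b,i\Lambda Q_b\ra=O(b)$. Differentiating $\la\eps,i\Lambda Q_b\ra=0$ therefore gives
\[
(d_0+o(1))\,b_s=2\la\eps,Q_b\ra+O(\|\eps\|_\loc^2+\Upsilon_b)+o(1)(\E+\sigma).
\]
With \eqref{en}, this proves both statements on $b_s$. Finally $\nabla Q_b$, $iQ_b$ and $i\Psi_b$ are orthogonal to $r^2Q_b$. Differentiating $\la\eps,r^2Q_b\ra=0$ gives $|\mu_1|\lesssim|b_s|+\E+\sigma+\Upsilon_b$.
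\end{proof}

\subsection{Virial estimate}

We now remove the localized error in \eqref{vir}. The use of Plancherel's theorem in time is classical (see for instance \cite{BZ}). The correction of $b$ is a storage function in the sense of Willems \cite{Wi}.

\begin{proposition}\label{P2}
There is a continuous function $\beta$ on $I$, locally of bounded variation, such that
\begin{equation}\label{beta}
|\beta-b|\lesssim\E,\qquad d\beta\ge\big(c(\E+\sigma)-\Upsilon^+_\beta\big)ds,\qquad\Upsilon_b\lesssim\Upsilon_\beta^++\E .
\end{equation}
Moreover $|\lambda_s/\lambda+\beta|\lesssim\E+\sigma+\Upsilon_\beta^+$ and, for $s_1<s_2$ in $I$,
\begin{equation}\label{lam}
\Big|\log\frac{\lambda(s_2)}{\lambda(s_1)}+\int_{s_1}^{s_2}\beta\Big|+\int_{s_1}^{s_2}\E\lesssim|\beta(s_1)|+|\beta(s_2)|+\int_{s_1}^{s_2}\Upsilon^+_\beta .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\kappa$ small with respect to the constants in \eqref{vir}, and take $R$ from Corollary \ref{C1}. By \eqref{eqe} and \eqref{mod},
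\[
\|\eps_s-\mathcal L\eps\|_{H^{-1}(B_R)}\le o(1)\E^{1/2}+C(\sigma+\Upsilon_b^{1/2}).
\]
Extend $\eps$ outside $[s_1,s_2]$ by $\chi(|s-s_1|)\eps(s_1)$ on the left and by $\chi(|s-s_2|)\eps(s_2)$ on the right. Apply Corollary \ref{C1} to its Fourier transform in $s$, and integrate in $\tau$. For $\delta$ and $\sigma$ small, we get
\[
\int_{s_1}^{s_2}\|\eps\|_\loc^2\le2\kappa\int_{s_1}^{s_2}\E+C\int_{s_1}^{s_2}(\sigma^2+\Upsilon_b)+C\E(s_1)+C\E(s_2).
\]
Together with \eqref{vir}, this gives constants $c_1,C_1>0$ such that
\[
b(s_1)-C_1\E(s_1)+\int_{s_1}^{s_2}\big(c_1(\E+\sigma)-C_1\Upsilon_b\big)\le b(s_2)+C_1\E(s_2).
\]
Define $\beta(s_2)$ as the maximum of the left side over $s_1\in[s_0,s_2]$. Then $|\beta-b|\le C_1\E$, and $\beta-\int(c_1(\E+\sigma)-C_1\Upsilon_b)$ is continuous and nondecreasing.

If $|b|\le|\beta|+\beta^2$, then $C_1\Upsilon_b\le\Upsilon_\beta^+$. Otherwise $b^2\lesssim|b|-|\beta|\lesssim\E$, so $\Upsilon_b\le|b|^3=o(1)\E$. This proves \eqref{beta}. The remaining claims follow from \eqref{beta} and the bound on $\mu_1$ in \eqref{vir}.
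\end{proof}

\subsection{Coercivity property}

\begin{lemma}\label{L6}
For $1/\delta\le A\le\infty$ we have, on $I$,
\[
c\Big(\E+\int\chi_A|\eps|^2\Big)-C(\sigma+e^{-A/4})\le\int\chi_A|v|^2-\|\phi\|^2-(d_0+\varpi)b^2\le CA^3\E+C(\sigma+e^{-A/4}),
\]
where $\varpi\to0$ as $(b,\sigma)\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{L3} and \eqref{en}, and with $\Upsilon_b\le|b|^3$,
\[
\int\chi_A|v|^2-\|\phi\|^2=(d_0+\varpi)b^2+\Big(\|\nabla\eps\|^2+\int\chi_A|\eps|^2-\mathcal V\Big)+o(1)\E+O(\sigma+e^{-A/4}).
\]
The upper bound follows from the Hardy inequality. For the lower bound, apply \eqref{coer} to $\chi_{A/2}\eps$. The localization errors are $o(1)(\E+\int\chi_A|\eps|^2)$, and $\mathcal C\eps$ is controlled by \eqref{mod}.
\end{proof}

\subsection{Mass flux}

From now on $\theta\in(0,\frac1{100})$ is fixed and $\sigma$ is small depending on $\theta$. Put
\[
b_\pm=(1\pm\theta)\frac\pi{|\log\sigma|},\qquad A_-=A_{b_-}=\sigma^{-o(1)} .
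\]
Then $\Upsilon^+_{b_-}\ll\sigma$ and $\Gamma_{b_+}\ge\sigma^{1-\theta/2}$. By \eqref{beta}, $d\beta\ge c\sigma\,ds$ while $|\beta|\le b_-$. So once $\beta\ge b_-$, this remains true. In this subsection we only consider such times. With $A=A_\beta\le A_-$ and a large constant $C_2$, define
\[
\Phi=-\int y\cdot\nabla\chi_A\,|v|^2\ge0,\qquad g(\beta)=\frac{C_2}{\beta A_\beta^2},\qquad\J=\int\chi_A|v|^2-\|\phi\|^2-\int_0^\beta g .
\]
Since $|\beta-b|\lesssim\E$, Lemma \ref{L6} gives
\begin{equation}\label{J}
(d_0-\varpi)\beta^2+c\E\le\J\le(d_0+\varpi)\beta^2+CA^3\E,\qquad\varpi\to0\ \text{ as }(\beta,\sigma)\to0 .
\end{equation}

\begin{lemma}\label{L7}
We have $d\J\le-\frac\beta4\Phi\,ds-\frac g2\,d\beta+(g\Upsilon_\beta^++C\sigma A^3)\,ds$.
\end{lemma}

\begin{proof}
Let $\mathcal N=\int\chi_A|v|^2\lesssim A^3$. By \eqref{eqv},
\[
d\mathcal N=\Phi\Big(\frac{\lambda_s}\lambda ds+d\log A\Big)+\Big(2\operatorname{Im}\int\bar v\,\nabla\chi_A\cdot\nabla v-\mu_2\cdot\int\nabla\chi_A|v|^2+2\mu_0\mathcal N\Big)ds .
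\]
The derivative of $\log A_\beta$ lies between $-\beta^{-2}$ and $-\beta^{-1}$. Proposition \ref{P2} then bounds the first parenthesis by $-\frac\beta2ds$.

Since $\int|\nabla\chi_A||v|^2\le\Phi/A$, the term in $\mu_2$ is at most $\beta\Phi/8$. By the Cauchy--Schwarz inequality, the term before it is at most $\beta\Phi/8+C(\E+e^{-A/2})/(\beta A^2)$. Also $\mu_0\mathcal N\lesssim\sigma A^3$. For $C_2$ large, \eqref{beta} shows that half of $-g\,d\beta$ absorbs the term in $\E$.
\end{proof}

The next lemma is a lower bound on the mass that tunnels through the barrier $1-b^2r^2/4$. It replaces the construction of the outgoing radiation in \cite{MR3}.

\begin{lemma}\label{L8}
Let $\beta_1=\beta(s_1)\ge b_+$, and write $A,\Gamma,\eta,\Theta$ for the values at $\beta_1$. Assume that $K=[s_1,s_1+A^3]\subset I$ and that $\beta\le\beta_1+\Gamma A^{16/5}$ on $K$. Then the mean value $\overline\Phi$ of $\Phi$ on $K$ is at least $\Gamma A^{-3/2}$.
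\end{lemma}

\begin{proof}
A bar denotes the mean value on $K$. We have $\sigma\le\Gamma$. By \eqref{beta} and \eqref{vir}, $\overline\E\lesssim\Gamma A^{1/5}$ and $|\beta-\beta_1|+|b-\beta_1|\le\Gamma A^4$ on $K$. Put $\tilde\eps=v-Q_{\beta_1}$ and $\mu=|b-\beta_1|+\sum_j|\mu_j|$. By \eqref{GN} and \eqref{mod}, the mean values of $\|\nabla\tilde\eps\|^2+\|\tilde\eps\|_\loc^2$, of $\int|\tilde\eps|^{p+1}$ and of $\mu^2$ are all $\lesssim\Gamma A^{1/5}$.

Take $\zeta\in C_c^\infty(K)$ with $\int\zeta=1$, $0\le\zeta\lesssim A^{-3}$ and $|\zeta'|\lesssim A^{-6}$. Let $W(r)$ be the spherical mean of $\int\zeta v\,ds$. By \eqref{eqv},
\[
\Delta W-W+i\beta_1\Lambda W+P_{\beta_1}^{p-1}W=h,
\]
where $|h|$ is bounded by the spherical mean of
\begin{equation}\label{h}
C\int\Big(|\zeta'||\tilde\eps|+\zeta\mu\big(|v|+\la y\ra|\nabla v|\big)+\zeta P_{\beta_1}^{p-1}|\tilde\eps|+\zeta|\tilde\eps|^p\Big)ds .
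\end{equation}
The function $z=r^{(d-1)/2}e^{i\beta_1r^2/4}W$ solves $z''=(n+\omega)z+\tilde h$. Here $n=1-\beta_1^2r^2/4$, $\int_1^\infty|\omega|\lesssim1$ and $|\tilde h|=r^{(d-1)/2}|h|$. Let $\kappa^2=\max(|n|,\eta^2)$ and $\mathcal Z^2=\kappa^2|z|^2+|z'|^2$. Then
\[
-\mathcal Z'\le\Big((\kappa'/\kappa)_-+\frac{|\kappa^2+n+\omega|}{2\kappa}\Big)\mathcal Z+|\tilde h| .
\]
The quantity $|\kappa^2+n|/(2\kappa)$ equals $\sqrt n$ where $n\ge\eta^2$ and vanishes where $n\le-\eta^2$. It is at most $\eta$ on the remaining interval, whose length is $\lesssim\eta^2/\beta_1$. The other terms have integral $\lesssim1/\eta$. Since $e^{\Theta(\infty)}=\Gamma^{-1/2}$, Grönwall's lemma gives, for $1\le r_1\le r_2\le2A$,
\begin{equation}\label{gron}
\mathcal Z(r_1)\le A^{1/100}\Big(\Gamma^{-1/2}\mathcal Z(r_2)+\int_1^{2A}e^\Theta|\tilde h|\,dr\Big).
\end{equation}
As $W$ is close to $Q$ in $L^2_\loc$, we can choose $r_1\in[1,2]$ with $\mathcal Z(r_1)\ge c$. Averaging over $[\frac54A,\frac74A]$, we can choose $r_2$ with
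\[
\mathcal Z(r_2)^2\lesssim A\overline\Phi+A^{-1}(\overline\E+e^{-A/2})\lesssim A\overline\Phi+\Gamma A^{-4/5}.
\]

We now estimate the contribution of the four terms of \eqref{h} to the integral in \eqref{gron}. We use $e^\Theta\le\Gamma^{-1/2}$, $e^\Theta P_{\beta_1}\le A^{1/100}$, and $\|\tilde\eps\|_{L^2(B_{2A})}\lesssim A^{3/2}(\|\nabla\tilde\eps\|+\|\tilde\eps\|_\loc)$.
\begin{itemize}
\item The first term gives $\Gamma^{-1/2}A^{1/2}\cdot A^{-3}\cdot A^{3/2}(\Gamma A^{1/5})^{1/2}=A^{-9/10}$.
\item The second gives $A^C\Gamma^{1/2}$, both for the part $Q_{\beta_1}$ and for the part $\tilde\eps$ of $v$.
\item The third gives $A^C\Gamma^{\min(p-1,1)/2}$.
\item The fourth gives $A^C\Gamma^{\frac p{p+1}-\frac12}$.
\end{itemize}
Each of these is small after multiplication by $A^{1/100}$. So \eqref{gron} yields $A^{1+1/50}\,\overline\Phi\gtrsim\Gamma$, which implies the claim.
\end{proof}

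\begin{proposition}\label{P3}
Let $s_2\in I$ satisfy $\beta(s_2)\ge b_-$ and $\J(s_2)\le\frac12$, and assume that $s_2+\sigma^{-1+\theta/4}\in I$. Then there is $s_3\in[s_2,s_2+\sigma^{-1+\theta/4}]$ such that, on $[s_3,s^*)$,
\begin{equation}\label{trap}
b_-\le\beta\le(1+2\theta)b_+,\qquad\E\lesssim b_+^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{One step.} Let $\beta_1=\beta(s_1)\ge b_+$, with the notation of Lemma \ref{L8}. The step starting at $s_1$ ends at $s_1+A^3$, or earlier if $\beta$ reaches $\beta_1+\Gamma A^{16/5}$. During the step, $|\beta-\beta_1|\le\Gamma A^4$. Since $\sigma A^6\le\Gamma$, the integral of $2g\Upsilon_\beta^++C\sigma A^3$ over the step is at most $\Gamma A^{23/20}$. By Lemma \ref{L7} and \eqref{beta}, $\J\le\J(s_1)+\beta_1^3$ as long as the step stays in $I$.

Suppose the step is completed in $I$. If it ends early, the term $-\frac g2d\beta$ contributes at most $-\Gamma A^{6/5}$. If not, Lemma \ref{L8} shows that the term $-\frac\beta4\Phi$ does. In both cases $\J$ decreases by at least $\Gamma A$. This is larger than $\sigma$, and larger than $\sigma^{1-\theta/3}$ times the length of the step.

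\emph{Iteration.} Let $\J_+=(1+\theta)d_0b_+^2$. Consider an interval on which $\J\ge\J_+$, starting at a time $s'\ge s_2$ with $\J(s')\le\frac12$. Wherever $\beta\le b_+$ on this interval, \eqref{J} gives $\E\ge A_-^{-4}$, so that $d\beta\ge cA_-^{-4}ds$. Hence $\beta\ge b_+$ after a time at most $A_-^5$, and this persists on the interval. Before that time $d\J\le\sigma^{1/2}ds$, so $\J$ grows by at most $\sigma^{1/3}$.

From then on we chain the steps. Since $\J\ge0$, the interval has length less than $\sigma^{-1+\theta/4}$. Since $\beta_1^2\lesssim\J(s_1)$, we have on it
\[
\J\le\J'+C(\J')^{3/2},\qquad\J'=\J(s')+\sigma^{1/3}.
\]
Taking $s'=s_2$ gives a time $s_3$ with $\J(s_3)\le\J_+$. Every later excursion above $\J_+$ starts from the value $\J_+$. Thus $\J\le(1+\theta)\J_+$ on $[s_3,s^*)$, and \eqref{trap} follows from \eqref{J}.
\end{proof}

\subsection{Control of the critical norm and conclusion}

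\begin{lemma}\label{L9}
If \eqref{trap} holds on $[s_3,s^*)$, then $\|\eps\|_B\le\|\eps(s_3)\|_B+Cb_+^{1/8}$ on this interval.
\end{lemma}

\begin{proof}
By \eqref{trap} we have $\Upsilon_\beta^+\le\sigma^{1/2}$. So \eqref{lam} gives, for $s_3\le s'\le s$,
\begin{equation}\label{dec}
\lambda(s)\le2\lambda(s')e^{-b_-(s-s')/2},\qquad\int_{s'}^s\E\lesssim b_++\sigma^{1/2}(s-s').
\end{equation}
Let $\tilde u=\lambda^{-2/(p-1)}e^{i\gamma}\eps(s,y)$. By \eqref{eqe}, $\partial_t\tilde u-i\Delta\tilde u=\lambda^{-2-2/(p-1)}e^{i\gamma}H(s,y)$, where
\[
H=i\big(f(v)-f(Q_b)\big)+i\Psi_b-b_s\partial_bQ_b+\mathcal MQ_b .
\]
By \eqref{GN} and \eqref{mod}, $\|H\|_{(p+1)/p}\lesssim\E^{1/2}+\sigma^{1/4}$.

Fix $R>0$ and set $B(s)=R^{-\sigma}\|\Pi_R\tilde u\|=(R/\lambda)^{-\sigma}\|\Pi_{R/\lambda}\eps\|$. Let $D=b_+^{-1/2}$. When $R\le D\lambda$, we have $B\le D\|\nabla\eps\|\lesssim b_+^{1/2}$.

Otherwise, let $s'\le s$ be the first time in $[s_3,s^*)$ at which $R\ge D\lambda$. Then $B(s')\le\|\eps(s_3)\|_B+Cb_+^{1/2}$. The free flow preserves $\|\Pi_R\tilde u\|$, and $\sigma+\vartheta\ge\frac14$. So Bernstein's inequality and \eqref{dec} give
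\[
B(s)-B(s')\lesssim\int_{s'}^s\Big(\frac\lambda R\Big)^{\sigma+\vartheta}\|H\|_{\frac{p+1}p}\lesssim D^{-1/4}\int_{s'}^se^{-b_-(s''-s')/8}\big(\E^{1/2}+\sigma^{1/4}\big)ds'' .
\]
By the Cauchy--Schwarz inequality and \eqref{dec}, the last integral is $\lesssim b_-^{-1/2}b_+^{1/2}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We choose $\delta$ first, then $\alpha\ll\delta^2$, and then $\sigma$. Assume that (i) fails. By scaling, we may suppose $\|\nabla u_0\|=\|\nabla Q\|$. Then $\|u_0\|^2\le\|Q\|^2+C\alpha$, and the energy and the momentum are bounded.

Define $\bar\lambda(t)$ by $\|\nabla u(t)\|=\bar\lambda^{\sigma-1}\|\nabla Q\|$. Let $t_1$ be the first time at which $\bar\lambda=\sigma^5$. Let $t_0$ be the last time before $t_1$ at which $\bar\lambda=\sigma^4$. Rescaled by $\bar\lambda(t_0)$, the function $u(t_0)$ has mass at most $\|Q\|^2+C\alpha$ and energy $O(\sigma^2)$. On bounded sets of $H^1$, the energies for $p$ and $p_*$ differ by $O(\sigma)$. By Proposition \ref{comp}, if $\alpha$ and $\sigma$ are small, the decomposition exists at $t_0$ and satisfies \eqref{boot}.

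Let $I=[s_0,s^*)$ be the maximal interval on which \eqref{boot} holds, with $s_0=s(t_0)$. On $I$ we have $\frac12\le\lambda/\bar\lambda\le2$. If $s^*<\infty$, then $\lambda$ is bounded below and $u$ continues past $s^*$, so one of the bounds in \eqref{boot} is saturated at $s^*$.

\emph{Step 1: the scales where the mass is almost invariant.} As long as $\sigma|\log\lambda|\le\alpha$, we have $\|v\|^2\le\|\phi\|^2+C\alpha$. Lemma \ref{L6} with $A=\infty$ then gives
\begin{equation}\label{early}
b^2+\|\eps\|_{H^1}^2\lesssim\alpha,
\end{equation}
which improves the first bound in \eqref{boot}. In particular $I$ contains $[s_0,s(t_1)]$.

If $\beta\le0$ on this interval, then \eqref{lam} and $\Upsilon_\beta^+\ll|\beta|$ give $\lambda(t_1)\ge\lambda(t_0)/2$, which is false. So $\beta(s_1)>0$ for some $s_1\le s(t_1)$. By \eqref{beta}, $\beta$ stays positive afterwards. Then \eqref{lam} gives $\lambda\le2\lambda(s_1)\le4\sigma^4$ on $[s_1,s^*)$, which improves the second bound in \eqref{boot}.

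\emph{Step 2: reaching the self-similar regime.} While $\beta\le b_-$, we have $d\beta\ge c\sigma\,ds$. So, if $I$ is long enough, there is a first time $s_2\ge s_1$ with $\beta(s_2)\ge b_-$, and $s_2-s_1\lesssim b_-/\sigma$. Up to the time $s_2+\sigma^{-1+\theta/4}$, \eqref{lam} gives
\[
\sigma|\log\lambda|\lesssim\sigma|\log\sigma|+b_-^2+\sigma^{\theta/4}\ll\alpha .
\]
Hence \eqref{early} holds there, and $I$ does contain all these times. Moreover $\J(s_2)\le\|v(s_2)\|^2-\|\phi\|^2\lesssim\alpha$. Proposition \ref{P3} gives $s_3$ such that \eqref{trap} holds on $[s_3,s^*)$, and $\|\eps(s_3)\|_B\lesssim\sqrt\alpha$. With Lemma \ref{L9}, we obtain on $[s_3,s^*)$
\[
|b|+\E^{1/2}+\|\eps\|_B\lesssim\sqrt\alpha+b_+^{1/8}\ll\delta .
\]
Therefore $s^*=+\infty$.

\emph{Step 3: the rate.} For $s_3\le s\le s'$, \eqref{lam} and \eqref{trap} give
\[
\frac{\lambda(s')^2}{\lambda(s)^2}=\exp\Big(-\frac{2\pi(1+O(\theta))}{|\log\sigma|}(s'-s)+O(b_+)\Big).
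\]
Hence $T<\infty$, and
\[
T-t=\int_s^\infty\lambda^2\,ds'=(1+O(\theta))\frac{|\log\sigma|}{2\pi}\,\lambda(s)^2 .
\]
By \eqref{trap} and Lemma \ref{L3}, $\|\nabla(v-Q)\|$ tends to $0$ with $\sigma$, uniformly for $s\ge s_3$. Since $\|\nabla u\|^2=\lambda^{2\sigma-2}\|\nabla v\|^2$ and $|\log\sigma|^\sigma\to1$, we obtain the bounds in (ii) with $C\theta$ in place of $\theta$. This is enough, because $\theta$ is arbitrary and $\alpha$ does not depend on it. Finally $|x_s|\le\lambda$ is integrable, so $x(t)$ converges.
\end{proof}

\end{document}
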